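\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[english]{babel}
\usepackage{hyperref}

\newtheorem{teo}{Theorem}
\newtheorem{Lemma}[teo]{Lemma}
\newtheorem{Cor}[teo]{Corollary}

\DeclareMathOperator{\spann}{span}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\er}{\mathbb{R}}
\newcommand{\en}{\mathbb{N}}
\newcommand{\zet}{\mathbb{Z}}
\newcommand{\ce}{\mathbb{C}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}

\title[Outer derivations of quotients]{A quotient of a von Neumann algebra with an outer derivation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L57, 46L10, 46M07, 03E75}
\keywords{outer derivation, quotient of a von Neumann algebra, ultraproduct, Luzin gap}

\begin{document}

\begin{abstract}
By an argument resembling the gap constructions of Choi, Farah and Ozawa and of Vignati, we show, in ZFC, that a von Neumann algebra on a separable Hilbert space can have a $C^*$-quotient with an outer derivation. The quotient is a norm ultraproduct of matrix algebras.

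We also obtain examples from algebras of types II and III, and outer automorphisms of a matrix ultraproduct that are arbitrarily close to the identity.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the following problem: if $M$ is a von Neumann algebra and $I$ is a norm closed ideal, is every derivation of $M/I$ inner? The derivations of $M$ are inner by the theorem of Kadison and Sakai (\cite{Kadison66}, \cite{Sakai66}), so it is equivalent to ask whether every derivation of $M/I$ lifts to $M$. The answer is positive when $M/I$ is simple (\cite{Sakai68}), and hence whenever $M$ is a factor with separable predual. Derivations also lift from any quotient of a separable $C^*$-algebra (\cite{Pedersen76}; see \cite{AEPT76} for the lifting problem in general). The case of a von Neumann algebra was left open by the work of the 1970s. In \cite{Elliott78}, for instance, innerness for a quotient of an $AW^*$-algebra has to be carried as a hypothesis. We know of no earlier counterexample, even under additional set theoretic axioms.

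We give a negative answer in ZFC. The algebra $M$ is a product of countably many matrix algebras, so it is finite, of type I, and has separable predual. The quotient is an ultraproduct, and in particular it is primitive. The derivation has norm $1$ and lies at distance $1$ from the inner derivations, although it agrees with an inner derivation on each separable subalgebra.

The scheme resembles that of \cite{CFO14} and its refinement in \cite{Vignati15}. There a Luzin gap is used to distribute $\aleph_1$ many twists along $\en$ in such a way that, in a corona algebra, countably many of them can be undone at once while uncountably many cannot. The outcome of \cite{Vignati15} is a cocycle on $\bigoplus_{\aleph_1}\zet/2\zet$ that is trivial exactly on the countable subgroups. Our derivation restricts to a cocycle with the same property. The new difficulty is that a derivation has to be defined on the whole quotient, and not only on the subalgebra generated by the twists. We use a coherent family of finite sets, similar to those in the finiteness condition of a Luzin gap, and we choose the twists so that every element commutes with all but countably many of them.

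Gluing inner maps along a chain of length $\aleph_1$ is also how outer automorphisms of coronas are built from the Continuum Hypothesis (\cite{PW07}, \cite{CF14}), and for the Calkin algebra some extra axiom is unavoidable (\cite{Farah11}). We avoid it by using a chain of nonseparable subalgebras. The chain is obtained by mapping $\mathcal P(\en)$ onto a large measure algebra, an idea we take from the work on chains of Boolean algebras (see \cite{Koppelberg77}). The twists are averages of projections, as in the quasicentral approximate units of \cite{Arveson77}, and the choice of an ultrafilter that makes them commute with a nonseparable algebra is modelled on the flat ultrafilters of \cite{FPS10}.

In Theorem \ref{second} the same scheme, run with an almost disjoint family, produces outer derivations that become inner in every primitive quotient. This gives examples from algebras of types II$_1$, II$_\infty$ and III as well, though these have nonseparable predual.

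Our method needs each matrix size to occur infinitely often. For the product $\prod_nM_n$, in which each size occurs once, we obtain a quotient with an outer derivation only under the Continuum Hypothesis (Corollary \ref{ch}).

\section{The main construction}
We write $\ad k$ for the derivation $b\mapsto[k,b]=kb-bk$. A derivation of $B$ is \emph{inner on} $E\subseteq B$ if it agrees on $E$ with $\ad k$ for some $k\in B$. All ultraproducts are taken in norm: $\prod_{\mathcal U}A_n$ is the quotient of the algebra $\prod_nA_n$ of bounded sequences by the ideal $\{(x_n)\mid\lim_{\mathcal U}\norm{x_n}=0\}$. Here is our main result.

\begin{teo}\label{main}
There are positive integers $d(n)$ and an ultrafilter $\mathcal U$ on $\en$ such that $B=\prod_{\mathcal U}M_{d(n)}$ has a derivation $\delta$ with the following properties:
\begin{enumerate}
\item\label{m1} $\norm\delta=1$, and $\norm{\delta-\ad k}\geq1$ for every $k\in B$;
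\item\label{m2} $\delta$ is inner on every separable subalgebra of $B$;
\item\label{m3} there is a $C^*$-subalgebra $\mathcal D\cong c_0(\aleph_1)$ of $B$ such that $\delta$ is not inner on any nonseparable subalgebra of $\mathcal D$.
\end{enumerate}
\end{teo}

The algebra $B$ is a quotient of the von Neumann algebra $\prod_nM_{d(n)}$. It is primitive, because it acts faithfully and irreducibly on the ultraproduct of the spaces $\ce^{d(n)}$. The obstruction can also be invisible in all irreducible representations:

\begin{teo}\label{second}
There is a unital $C^*$-algebra $C$ such that $\ell_\infty(\en,C)/c_0(\en,C)$ has an outer derivation which induces an inner derivation on each primitive quotient. One can take $C$ to be a factor of any of the types $\mathrm{II}_1$, $\mathrm{II}_\infty$ and $\mathrm{III}$, or an ultraproduct of a sequence of matrix algebras.
\end{teo}

We begin in finite dimensions. For $d\geq2$ let $X_d$ be the set of triples $(z,\xi,\eta)$, where $z\in M_d$ is a positive contraction of rank at most $\sqrt d$ and $\xi,\eta\in\ce^d$ are unit vectors with
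\[z\xi=\xi,\qquad z\eta=0.\]
This is a nonempty compact metrizable space. Given such a triple, let $v=\langle\,\cdot\,,\eta\rangle\xi$ and $q=vv^*+v^*v$. The vectors $\xi$ and $\eta$ are orthogonal, and $q$ is the projection onto their span. Moreover $zv=v$, $vz=0$, and $z+q$ has rank at most $2\sqrt d$.

\begin{Lemma}\label{finite}
For $r\geq1$ and $\epsilon>0$ there is $D=D(r,\epsilon)$ with the following property. If $d\geq D$, $b_1,\ldots,b_r\in M_d$ are contractions and $K\subseteq\ce^d$ is a subspace of dimension at most $r\sqrt d$, then some $(z,\xi,\eta)\in X_d$ satisfies $(z+q)K=0$ and
\[\norm{[z,b_i]}<\epsilon,\qquad\norm{qb_iq-\langle b_i\xi,\xi\rangle q}<\epsilon\qquad(1\leq i\leq r).\]
\end{Lemma}
\begin{proof}
Fix an integer $L>2/\epsilon$. Let $N$ be so large that among any $N$ points of the closed unit polydisc of $\ce^r$ there are two whose coordinates all differ by less than $\epsilon$. Choose $D$ so that for $d\geq D$
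\[(2r+1)^L\leq\sqrt d\qquad\text{and}\qquad(2r+1)^L(r\sqrt d+N)<d.\]

For a subspace $E\subseteq\ce^d$ put $T(E)=E+\sum_ib_iE+\sum_ib_i^*E$. Then $\dim T(E)\leq(2r+1)\dim E$, and $E'\perp T(E)$ if and only if $T(E')\perp E$. Counting dimensions, we can successively pick unit vectors $\xi_1,\ldots,\xi_N$ with
\[\xi_k\perp T^L\big(K+\spann\{\xi_j\mid j<k\}\big).\]
By the choice of $N$ there are $j<k$ such that $\xi=\xi_j$ and $\eta=\xi_k$ satisfy $\abs{\langle b_i\xi,\xi\rangle-\langle b_i\eta,\eta\rangle}<\epsilon$ for all $i$. Since $\eta\perp T(\ce\xi)$, we also have $\langle b_i\xi,\eta\rangle=\langle b_i\eta,\xi\rangle=0$. This gives the second estimate. Clearly $qK=0$.

Let $P_l$ be the projection onto $T^l(\ce\xi)$, and set
\[z=\frac1L\sum_{l=0}^{L-1}P_l.\]
Then $z\xi=\xi$. The range of $z$ lies in $T^L(\ce\xi)$, which has dimension at most $\sqrt d$ and is orthogonal to $\eta$ and to $K$. Hence $(z,\xi,\eta)\in X_d$ and $zK=0$.

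Finally, let $Q_0=P_0$ and $Q_l=P_l-P_{l-1}$ for $l\geq1$. Both $b_i$ and $b_i^*$ map the range of $P_l$ into that of $P_{l+1}$, so
\[[P_l,b_i]=Q_lb_iQ_{l+1}-Q_{l+1}b_iQ_l.\]
The $Q_l$ are pairwise orthogonal, so $\sum_lQ_lb_iQ_{l+1}$ and $\sum_lQ_{l+1}b_iQ_l$ are contractions. Thus $\norm{[z,b_i]}\leq2/L<\epsilon$.
\end{proof}

We turn to the combinatorics; ``almost all'' will mean all but finitely many. An almost disjoint family $\{A_\alpha\}_{\alpha\in\aleph_1}$ is a Luzin gap when the sets $\{\alpha<\beta\mid A_\alpha\cap A_\beta\subseteq n\}$ are finite. As $n$ grows, these sets exhaust $\beta$. We need finite sets of this kind which are also compatible for different values of $\beta$. Their existence is classical (compare the coherent finite-to-one maps of \cite{Todorcevic07}), and we include the short proof.

\begin{Lemma}\label{coherent}
There are finite sets $F_\beta(n)\subseteq\beta$, for $\beta\in\aleph_1$ and $n\in\en$, such that
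\begin{enumerate}
\item\label{c1} if $\alpha<\beta$, then $\alpha\in F_\beta(n)$ for almost all $n$;
\item\label{c2} if $\beta<\gamma$, then $F_\gamma(n)\cap\beta=F_\beta(n)$ for almost all $n$.
\end{enumerate}
\end{Lemma}
\begin{proof}
We secure (\ref{c2}) by recursion. Let $F_0(n)=\emptyset$ and $F_{\beta+1}(n)=F_\beta(n)\cup\{\beta\}$. If $\gamma$ is a limit ordinal, take $\beta_0<\beta_1<\cdots$ cofinal in $\gamma$, and $0=n_0<n_1<\cdots$ such that
\[F_{\beta_k}(n)\cap\beta_j=F_{\beta_j}(n)\qquad\text{whenever }j\leq k\text{ and }n\geq n_k.\]
Put $F_\gamma(n)=F_{\beta_k}(n)$ for $n_k\leq n<n_{k+1}$. Then $F_\gamma(n)\cap\beta_j=F_{\beta_j}(n)$ for all $n\geq n_j$. Every $\beta<\gamma$ lies below some $\beta_j$, so (\ref{c2}) holds at $\gamma$. Condition (\ref{c1}) follows from (\ref{c2}), because $\alpha\in F_{\alpha+1}(n)$ for all $n$.
\end{proof}

The next lemma provides the twists, together with the chain that takes the place of the Continuum Hypothesis.

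\begin{Lemma}\label{chain}
There is an ultraproduct $C$ of a sequence of matrix algebras which is the union of an increasing chain $\{C_\alpha\}_{\alpha\in\aleph_1}$ of unital $C^*$-subalgebras, and there are positive contractions $z_\alpha\in C_{\alpha+1}$ and nonzero partial isometries $v_\alpha\in C_{\alpha+1}$ such that, with $q_\alpha=v_\alpha v_\alpha^*+v_\alpha^*v_\alpha$,
\begin{enumerate}
\item[(a)] $z_\alpha v_\alpha=v_\alpha$ and $v_\alpha z_\alpha=0$;
\item[(b)] $(z_\alpha+q_\alpha)(z_\beta+q_\beta)=0$ for $\alpha\neq\beta$;
\item[(c)] $z_\alpha$ commutes with $C_\alpha$;
\item[(d)] $q_\alpha C_\alpha q_\alpha=\ce q_\alpha$.
\end{enumerate}
\end{Lemma}
\begin{proof}
We first construct $C$ as a quotient of a larger von Neumann algebra. Fix a Borel probability measure of full support on each $X_d$. Give $\Omega_d=X_d^{\aleph_1}$ the product $\sigma$-algebra and the product measure, and let $\Omega$ be the disjoint union of the measure spaces $\Omega_d$, $d\geq2$. Put
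\[W=\prod_{d\geq2}L^\infty(\Omega_d,M_d),\]
and regard its elements as matrix valued functions on $\Omega$. Let $W_\alpha$ be the subalgebra of functions that depend only on the coordinates below $\alpha$. A measurable function depends on countably many coordinates, so $W=\bigcup_\alpha W_\alpha$. The $\alpha$-th coordinate of $\omega\in\Omega$ is a triple $(z_\alpha(\omega),\xi_\alpha(\omega),\eta_\alpha(\omega))$. This defines elements $z_\alpha,v_\alpha,q_\alpha\in W_{\alpha+1}$ satisfying (a).

For $\alpha\in\aleph_1$ and $\epsilon>0$, a \emph{condition at $\alpha$} is a subset of $\Omega$ of one of the forms
\begin{gather*}
\{\omega\mid\norm{[z_\alpha,b](\omega)}<\epsilon\ \text{ and }\ \norm{(q_\alpha bq_\alpha-\langle b\xi_\alpha,\xi_\alpha\rangle q_\alpha)(\omega)}<\epsilon\},\\
\{\omega\mid\norm{(z_\alpha+q_\alpha)(\omega)\,(z_\beta+q_\beta)(\omega)}<\epsilon\},
\end{gather*}
where $b\in W_\alpha$ is a contraction and $\beta<\alpha$. For $b$ we use a representative that is everywhere contractive and depends only on the coordinates below $\alpha$.

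We claim that finitely many conditions meet $\Omega_d$ in a set of positive measure for all large $d$. Suppose there are $m$ of them, let $\epsilon$ be the least of their parameters, and let $d\geq D(2m,\epsilon)$. Let $\alpha_1<\cdots<\alpha_k$ be the ordinals at which they are imposed, and let $G_j\subseteq\Omega_d$ be the set where those at $\alpha_j$ hold. Then $G_j$ depends only on the coordinates up to and including $\alpha_j$. Fix the coordinates below $\alpha_j$. The values of the $\alpha_j$-th coordinate that give a point of $G_j$ form an open subset of $X_d$. This subset is nonempty by Lemma \ref{finite}, applied with $K$ the span of the ranges of the relevant matrices $(z_\beta+q_\beta)(\omega)$. It therefore has positive measure. Since $G_1\cap\cdots\cap G_{j-1}$ depends only on the coordinates below $\alpha_j$, Fubini's theorem and induction on $j$ prove the claim.

By the claim, there is a character $\chi$ of $L^\infty(\Omega)$ that takes the value $1$ on the indicator function of every condition. The formula
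\[\norm b_\chi=\chi\big(\omega\mapsto\norm{b(\omega)}\big)\]
defines a $C^*$-seminorm on $W$. Let $C$ be the quotient of $W$ by its kernel and $C_\alpha$ the image of $W_\alpha$. We keep the names $z_\alpha,v_\alpha,q_\alpha$ for the images of these elements. Then $\norm{v_\alpha}_\chi=1$, and (a), (b) and (c) hold by the choice of $\chi$. If $b\in W_\alpha$ is a contraction and $\lambda=\langle b\xi_\alpha,\xi_\alpha\rangle\in L^\infty(\Omega)$, then
\[\norm{q_\alpha bq_\alpha-\lambda q_\alpha}_\chi=0\qquad\text{and}\qquad\norm{\lambda q_\alpha-\chi(\lambda)q_\alpha}_\chi=\chi(\abs{\lambda-\chi(\lambda)})=0,\]
which gives (d).

It remains to see that $C$ is an ultraproduct over a countable set. The measure algebra of $\Omega_d$ is a complete Boolean algebra of cardinality at most $\aleph_1^{\aleph_0}=2^{\aleph_0}$. By the Fichtenholz--Kantorovich theorem, $\mathcal P(\en)$ contains a free Boolean algebra on $2^{\aleph_0}$ generators, and we map this subalgebra onto the measure algebra. By Sikorski's theorem, a homomorphism into a complete Boolean algebra extends to any larger Boolean algebra, here to $\mathcal P(\en)$. (Both theorems can be found in \cite{Koppelberg89}.) Extending linearly and by continuity, we get a surjective unital $*$-homomorphism $\rho_d\colon\ell_\infty\to L^\infty(\Omega_d)$.

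The surjection $\rho_d\otimes\mathrm{id}\colon\ell_\infty(\en,M_d)\to L^\infty(\Omega_d,M_d)$ commutes with taking pointwise norms. This is clear for sequences with finitely many values, and these are dense. Elements lift with the same norm, so the product of these maps is a surjection
\[\rho\colon\prod_{d\geq2}\ell_\infty(\en,M_d)\to W.\]
On the centre of the domain, $\chi\circ\rho$ is a character, hence the limit along an ultrafilter $\mathcal U_0$ on the countable set of pairs $(d,m)$. Therefore $\norm{\rho(x)}_\chi=\lim_{\mathcal U_0}\norm{x(d,m)}$ for every $x$, and $C\cong\prod_{\mathcal U_0}M_d$.
\end{proof}

By (a) we have $v_\alpha^2=0$, so $q_\alpha$ is a projection, and it is the unit of the copy of $M_2$ generated by $v_\alpha$. By (b), the elements $z_\alpha$ and $q_\alpha$ are orthogonal to $z_\beta$ and $q_\beta$ whenever $\alpha\neq\beta$.

Fix a nonprincipal ultrafilter $\mathcal V$ on $\en$ and let $B=\prod_{\mathcal V}C$. We identify $C$ with the constant sequences. The algebra $B$ is the quotient of the von Neumann algebra
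\[M=\prod_{(n,d,m)}M_d\]
by the kernel of the seminorm $\lim_{n\to\mathcal V}\lim_{(d,m)\to\mathcal U_0}\norm{x(n,d,m)}$. This iterated limit is the limit along an ultrafilter on a countable set, so $B$ has the form required in Theorem \ref{main}. Let $B_\beta$ be the image of $\ell_\infty(\en,C_\beta)$ in $B$. Every countable subset of $C$ lies in some $C_\beta$, and therefore every countable subset of $B$ lies in some $B_\beta$.

For $t=(t_\alpha)\in\ell_\infty(\aleph_1)$ and $\beta\in\aleph_1$, let $h^t_\beta\in B_\beta$ be the class of the sequence
\[n\mapsto\sum_{\alpha\in F_\beta(n)}t_\alpha z_\alpha.\]
The $z_\alpha$ are orthogonal, so this sequence is bounded by $\norm t$. If $\beta<\gamma$, Lemma \ref{coherent}(\ref{c2}) shows that $h^t_\gamma-h^t_\beta$ is represented by the sums over $F_\gamma(n)\setminus\beta$. By (c) it commutes with $B_\beta$. Hence
\[\delta_t(b)=[h^t_\beta,b]\qquad(b\in B_\beta)\]
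is a well defined bounded derivation of $B$. From (a), (b) and Lemma \ref{coherent}(\ref{c1}) we get
\begin{equation}\label{eigen}
\delta_t(v_\alpha)=t_\alpha v_\alpha,\qquad\delta_t(v_\alpha^*)=-t_\alpha v_\alpha^*,\qquad\delta_t(q_\alpha)=0.
\end{equation}
Applying (d) in each coordinate and taking the limit of the scalars along $\mathcal V$, we also get
\begin{equation}\label{scalar}
q_\alpha B_\gamma q_\alpha=\ce q_\alpha\qquad(\alpha\geq\gamma).
\end{equation}

\begin{Lemma}\label{support}
For every $k\in B$ we have $\norm{\delta_t-\ad k}\geq\abs{t_\alpha}$ for all but countably many $\alpha$. Consequently the following are equivalent:
\begin{enumerate}
\item\label{s1} $\delta_t$ lifts to a derivation of $M$;
\item\label{s2} $\delta_t$ is inner;
\item\label{s3} $\delta_t$ is a norm limit of inner derivations;
\item\label{s4} $t$ has countable support.
\end{enumerate}
\end{Lemma}
\begin{proof}
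Choose $\gamma$ with $k\in B_\gamma$, and let $\alpha\geq\gamma$. By \eqref{scalar},
\[q_\alpha[k,v_\alpha]q_\alpha=[q_\alpha kq_\alpha,v_\alpha]=0.\]
Together with \eqref{eigen} this gives $q_\alpha\big(\delta_t(v_\alpha)-[k,v_\alpha]\big)q_\alpha=t_\alpha v_\alpha$, which proves the estimate.

If (\ref{s3}) holds, the estimate shows that each set $\{\alpha\mid\abs{t_\alpha}>1/j\}$ is countable, so (\ref{s4}) holds. If $t$ is supported in $\beta$, then $h^t_\gamma=h^t_\beta$ for all $\gamma\geq\beta$, so $\delta_t=\ad h^t_\beta$. Thus (\ref{s4}) implies (\ref{s2}), which implies (\ref{s3}). Finally, inner derivations lift, and every derivation of a von Neumann algebra is inner (\cite{Kadison66}, \cite{Sakai66}). So (\ref{s1}) and (\ref{s2}) are equivalent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $t_\alpha=1$ for all $\alpha$, and write $\delta=\delta_t$ and $h_\beta=h^t_\beta$. Since $0\leq h_\beta\leq1$, for $b\in B_\beta$ we have
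\[\norm{\delta(b)}=\norm{[h_\beta-\tfrac12,b]}\leq\norm b.\]
With Lemma \ref{support} this proves (\ref{m1}). A separable subalgebra of $B$ lies in some $B_\beta$, where $\delta$ agrees with $\ad h_\beta$. This proves (\ref{m2}).

For (\ref{m3}), consider the pairwise orthogonal nonzero projections
\[p_\alpha=\tfrac12(q_\alpha+v_\alpha+v_\alpha^*),\]
and let $\mathcal D\cong c_0(\aleph_1)$ be their closed span. Suppose that $\delta$ agrees with $\ad k$ on $E\subseteq\mathcal D$, where $k\in B_\gamma$. Let $e=\sum_\beta c_\beta p_\beta\in E$ and $\alpha\geq\gamma$. Then $q_\alpha e=eq_\alpha=c_\alpha p_\alpha$, so \eqref{scalar} gives
\[q_\alpha[k,e]q_\alpha=[q_\alpha kq_\alpha,c_\alpha p_\alpha]=0.\]
On the other hand, by \eqref{eigen},
\[q_\alpha\delta(e)q_\alpha=\delta(q_\alpha eq_\alpha)=\tfrac12c_\alpha(v_\alpha-v_\alpha^*).\]
Hence $c_\alpha=0$. So $E$ is contained in $\overline\spann\{p_\beta\mid\beta<\gamma\}$, which is separable.
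\end{proof}

For Theorem \ref{second} the twists need not be orthogonal. As in \cite{Vignati15}, we keep them apart by placing them on the members of an almost disjoint family.

\begin{proof}[Proof of Theorem \ref{second}]
We will only use that $C$ is the union of an increasing chain $\{C_\alpha\}_{\alpha\in\aleph_1}$ of unital $C^*$-subalgebras, with contractions $z_\alpha,v_\alpha\in C_{\alpha+1}$ such that
\begin{equation}\label{weak}
[z_\alpha,b]=0\quad\text{and}\quad\norm{[z_\alpha-b,v_\alpha]}\geq1\qquad(b\in C_\alpha).
\end{equation}
The ultraproduct of Lemma \ref{chain} has this property, since there $q_\alpha[z_\alpha-b,v_\alpha]q_\alpha=v_\alpha$.

To obtain factors, let $R$ be the von Neumann tensor product of $\aleph_1$ copies of $M_2$ with respect to the trace $\tau$, and let $R_\alpha$ be generated by the copies with index below $\alpha$. Let $P$ be a factor with a faithful normal state $\varphi$. Put $C=P\mathbin{\bar\otimes}R$ and $C_\alpha=P\mathbin{\bar\otimes}R_\alpha$. Each vector of $L^2(C,\varphi\otimes\tau)$ lies in some $L^2(C_\alpha,\varphi\otimes\tau)$. Hence each element of $C$ is fixed by the state preserving conditional expectation onto some $C_\alpha$, and $C=\bigcup_\alpha C_\alpha$. The matrix units $z_\alpha=e_{11}$ and $v_\alpha=e_{12}$ of the $\alpha$-th copy of $M_2$ satisfy \eqref{weak}. Taking for $P$ the scalars, $\mathcal B(\ell_2)$, or a type III factor with separable predual gives the three types.

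We use $\Lambda=\en\times\en$ as the index set in place of $\en$. Put
\[Y_\beta=\{(n,j)\mid0\leq j<\abs{F_\beta(n)}\},\qquad A_\beta=\{(n,\abs{F_\beta(n)})\mid n\in\en\}.\]
For $(n,j)\in Y_\beta$ let $g_\beta(n,j)$ be the element of $F_\beta(n)$ that has exactly $j$ predecessors in $F_\beta(n)$. If $\beta<\gamma$, then for almost all $n$ the set $F_\beta(n)\cup\{\beta\}$ is an initial segment of $F_\gamma(n)$. So, outside a finite subset of $\Lambda$, we have $Y_\beta\cup A_\beta\subseteq Y_\gamma$ and
\begin{equation}\label{labels}
g_\gamma=g_\beta\text{ on }Y_\beta,\qquad g_\gamma=\beta\text{ on }A_\beta,\qquad g_\gamma\geq\beta\text{ on }Y_\gamma\setminus Y_\beta.
\end{equation}
In particular the infinite sets $A_\beta$ are almost disjoint.

Let $\mathcal Q=\ell_\infty(\Lambda,C)/c_0(\Lambda,C)$ and let $\mathcal Q_\beta$ be the image of $\ell_\infty(\Lambda,C_\beta)$, so that $\mathcal Q=\bigcup_\beta\mathcal Q_\beta$. Let $a_\beta\in\mathcal Q$ be the class of the function equal to $z_{g_\beta(\lambda)}$ at $\lambda\in Y_\beta$ and to $0$ elsewhere. For $\beta<\gamma$, the element $a_\gamma-a_\beta$ commutes with $\mathcal Q_\beta$ by \eqref{weak} and \eqref{labels}. Hence $\Delta(b)=[a_\beta,b]$, for $b\in\mathcal Q_\beta$, defines a derivation of $\mathcal Q$.

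Let $k\in\ell_\infty(\Lambda,C_\gamma)$, and regard $v_\gamma$ as a constant function. Then $\Delta(v_\gamma)=[a_{\gamma+1},v_\gamma]$. So $\Delta(v_\gamma)-[k,v_\gamma]$ has a representative whose value at almost all $\lambda\in A_\gamma$ is $[z_\gamma-k(\lambda),v_\gamma]$. By \eqref{weak} its norm in $\mathcal Q$ is at least $1$. Thus $\Delta$ is outer.

Now let $\pi$ be an irreducible representation of $\mathcal Q$. It maps each central projection $1_{Y_\beta}$ to $0$ or $1$. If all of them are mapped to $0$, then $\pi(a_\beta)=0$ for all $\beta$, and $\pi\circ\Delta=0$. If $\pi(1_{Y_\beta})=1$, then $\pi(a_\gamma)=\pi(a_\beta)$ for all $\gamma\geq\beta$ by \eqref{labels}, so $\pi(\Delta(b))=[\pi(a_\beta),\pi(b)]$ for all $b\in\mathcal Q$. In both cases the induced derivation of $\pi(\mathcal Q)$ is inner.
\end{proof}

We close with some consequences of the first construction. The symmetries $1-2p_\alpha$ define a unitary representation $w$ of $\bigoplus_{\aleph_1}\zet/2\zet$ in $B$. By Theorem \ref{main}, the bounded cocycle $g\mapsto\delta(w_g)w_g^*$ is a coboundary on a subgroup exactly when that subgroup is countable. This is the phenomenon of \cite{Vignati15}, now in an algebra with trivial centre and for a cocycle that extends to the whole unitary group. Moreover, by Lemma \ref{support} the Hochschild cohomology group $H^1(B,B)$ contains the quotient of $\ell_\infty(\aleph_1)$ by the countably supported functions.

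In Lemma \ref{chain} one may let $d$ range over any infinite set, since the claim in its proof holds for all large $d$. Also, an infinite dimensional abelian von Neumann algebra maps onto $\ell_\infty$: choose a character under each member of an infinite orthogonal sequence of nonzero projections. Therefore every von Neumann algebra whose type I$_d$ summand is infinite dimensional for infinitely many $d$ has a primitive quotient with an outer derivation.

An automorphism of a von Neumann algebra at distance less than $2$ from the identity is inner (\cite{KR67}). For quotients no positive distance suffices.

\begin{Cor}\label{aut}
The ultraproduct $B$ has a norm continuous group of automorphisms $(\sigma_s)_{s\in\er}$ such that $\sigma_s$ is outer whenever $s\notin2\pi\zet$.
\end{Cor}
\begin{proof}
Let $\sigma_s=\exp(is\delta)$, which agrees with $\Ad e^{ish_\beta}$ on $B_\beta$. By \eqref{eigen}, $\sigma_s(q_\alpha)=q_\alpha$ and $\sigma_s(v_\alpha)=e^{is}v_\alpha$. Suppose that $\sigma_s=\Ad u$ for a unitary $u\in B_\gamma$. Then $u$ commutes with $q_\gamma$, so by \eqref{scalar} the element $uq_\gamma$ is a scalar multiple of $q_\gamma$. Hence $u$ commutes with $v_\gamma$, and $e^{is}=1$.
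\end{proof}

Under the Continuum Hypothesis, neither the sizes nor the ultrafilter have to be specially chosen.

\begin{Cor}\label{ch}
Assume the Continuum Hypothesis. If $\mathcal U$ is an ultrafilter on $\en$ and $\lim_{\mathcal U}d(n)=\infty$, then $\prod_{\mathcal U}M_{d(n)}$ has an outer derivation.
\end{Cor}
\begin{proof}
We may assume that $d(n)\geq2$ for all $n$. Enumerate the ultraproduct as $C=\{c_\alpha\mid\alpha\in\aleph_1\}$. We recursively choose separable unital subalgebras $C_\alpha$ and sequences $x_\alpha\in\prod_nX_{d(n)}$. Each $x_\alpha$ determines elements $z_\alpha,v_\alpha,q_\alpha$ of $C$. Start with $C_0=\ce$, and take closures of unions at limit stages.

Given $C_\alpha$, let $b_1,b_2,\ldots\in\prod_nM_{d(n)}$ be contractions whose classes form a dense subset of its unit ball. Write $\alpha$ as an increasing union of sets $S_r$ with $\abs{S_r}\leq r$. Let $r(n)$ be the largest $r\leq n$ with $d(n)\geq D(2r,1/r)$. This number is defined on a set in $\mathcal U$ and tends to infinity along $\mathcal U$. On that set, obtain $x_\alpha(n)$ from Lemma \ref{finite}, applied with $\epsilon=1/r(n)$ to the matrices $b_i(n)$, $i\leq r(n)$, and to the span of the ranges of $z_\beta(n)+q_\beta(n)$, $\beta\in S_{r(n)}$. Elsewhere choose $x_\alpha(n)$ arbitrarily. Put $C_{\alpha+1}=C^*(C_\alpha,z_\alpha,v_\alpha,c_\alpha)$.

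Then $C=\bigcup_\alpha C_\alpha$, and (a)--(d) of Lemma \ref{chain} hold. These properties are all that was used to construct $\delta$ and to show that it is outer, so $\prod_{\mathcal V}C$ has an outer derivation. The algebras $C$ and $\prod_{\mathcal V}C$ are elementarily equivalent, countably saturated and of density character $\aleph_1$. Any two such $C^*$-algebras are isomorphic (see \cite[Chapter 16]{Farah19}).
\end{proof}

We do not know whether ZFC alone gives a quotient with an outer derivation for $\prod_nM_n$, or for $\ell_\infty(\en,\mathcal B(\ell_2))$.

\end{document}
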